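\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Total curvature and Morse index]{Embedded minimal hypersurfaces in spheres, total curvature and Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Perdomo's conjecture: on a closed embedded minimal hypersurface of $\Sp^{n+1}$ other than an equator, the mean value of $|A|^2$ is at least $n$, with equality only for the Clifford hypersurfaces. As a consequence, Urbano's theorem extends to embedded hypersurfaces of every dimension: the Morse index equals $n+3$ only for the Clifford hypersurfaces.
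\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma^n$, $n\geq 2$, be a closed minimal hypersurface of the unit sphere $\Sp^{n+1}$, with second fundamental form $A$ and volume $|\Sigma|$. Its scalar curvature is $n(n-1)-|A|^2$. When $\Sigma$ is two-sided, its \emph{Morse index} is the number of negative eigenvalues of $-\Delta-|A|^2-n$.

An equator has $A=0$ and index one. The next examples are the \emph{Clifford hypersurfaces}, that is, the rotated copies of
$$\Sp^k\big(\sqrt{k/n}\big)\times \Sp^{n-k}\big(\sqrt{(n-k)/n}\big),\qquad 1\le k\le n-1.$$
They have $|A|^2\equiv n$ and index $n+3$.

Suppose that $\Sigma$ is not an equator. Simons \cite{Sim} showed that $\max|A|^2\geq n$, and by \cite{CCK,Law} equality characterizes the Clifford hypersurfaces. The index of $\Sigma$ is at least $n+3$ (see \cite{ES}). For $n=2$, Urbano \cite{Urb} proved that only the Clifford torus has index five. His theorem is an essential step in the proof of the Willmore conjecture by Marques and Neves \cite{MN14}. These facts lead to two questions.

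\vspace{2mm}
\noindent\textbf{Question 1:} \emph{If $\Sigma$ is embedded and is not an equator, is the mean value of $|A|^2$ at least $n$, with equality only for the Clifford hypersurfaces?}

\vspace{1mm}
\noindent\textbf{Question 2:} \emph{If $\Sigma$ has index $n+3$, is it a Clifford hypersurface?}
\vspace{2mm}

A positive answer to the first question is known as Perdomo's conjecture (see \cite{Pe2,Pe3,GL}). Embeddedness is necessary: for $n\geq 3$ there are immersed rotational examples with mean value less than $n$ \cite{Pe2}. For $n=2$, the Gauss--Bonnet formula turns the equality case into Lawson's conjecture, which was proved by Brendle \cite{B1}. For general $n$, Ge and Li \cite{GL} bounded the mean value from below by a positive constant depending only on $n$.

A positive answer to the second question has also been conjectured (see \cite{Pe1} and the survey \cite{Al}). For $n\geq3$ it was known under extra hypotheses, such as constant scalar curvature \cite{GBD} or antipodal symmetry \cite{Pe1}. Chen and Wang \cite{CW} showed that the index is at least $n+4$ if the first nonzero Laplace eigenvalue is less than $n$. A Euclidean counterpart, characterizing the catenoid by its index, was recently proved by Chodosh and Gianocca \cite{CG}.

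We answer the first question in all dimensions.

\begin{theorem}\label{A}
Let $\Sigma\subset\Sp^{n+1}$ be a closed embedded minimal hypersurface which is not an equator. Then
$$\int_\Sigma|A|^2\,dv\geq n|\Sigma|.$$
Equality holds if and only if $\Sigma$ is a Clifford hypersurface.
\end{theorem}

Equivalently, the total scalar curvature of $\Sigma$ is at most $n(n-2)|\Sigma|$. Perdomo \cite{Pe3} showed that index $n+3$ forces the opposite inequality. We thus answer the second question for embedded hypersurfaces.

\begin{theorem}\label{B}
A closed embedded minimal hypersurface of $\Sp^{n+1}$ with index at most $n+3$ is an equator or a Clifford hypersurface.
\end{theorem}

Our method does not address Question 2 for hypersurfaces with self-intersections. The embedded case is the one which arises in min-max theory. The first $n+2$ min-max widths $\omega_p$ of $\Sp^{n+1}$ are equal to $|\Sp^n|$, and Theorem \ref{B} gives information on the next one.

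\begin{corollary}\label{C}
For $2\leq n\leq 6$, the width $\omega_{n+3}(\Sp^{n+1})$ is the volume of a Clifford hypersurface. In particular,
$$\omega_6(\Sp^4)=\frac{16\pi^2}{3\sqrt3}.$$
\end{corollary}

The case $n=2$ is due to Nurser \cite{Nur}, building on \cite{MN14}. For $n\geq 4$ we do not determine which Clifford hypersurface occurs.

\subsection{Touching balls of embedded hypersurfaces}
Let $\nu$ be a unit normal of $\Sigma\subset\Sp^{n+1}\subset\R^{n+2}$. For distinct points $x,y\in\Sigma$, set
\begin{equation}\label{k}
k(x,y):=\frac{\la\nu(x),y\ra}{1-\la x,y\ra}.
\end{equation}
This is the principal curvature of the hypersphere which is tangent to $\Sigma$ at $x$ and passes through $y$. We define
\begin{equation}\label{mu}
\mu_+(x):=\sup_{y\neq x}k(x,y),\qquad \mu_-(x):=-\inf_{y\ne x}k(x,y),\qquad \sigma:=\mu_++\mu_-.
\end{equation}
Thus $\mu_\pm(x)$ are the boundary curvatures of the two maximal balls in the complement of $\Sigma$ which touch $\Sigma$ at $x$. They are finite because $\Sigma$ is embedded.

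The two-point method based on $k$ was developed by Andrews \cite{An} and Andrews--Langford--McCoy \cite{ALM} for curvature flows. It was applied to surfaces in $\Sp^3$ by Brendle \cite{B1} and Andrews--Li \cite{AL}.

\subsection{The effect of embeddedness on the total curvature}
One step of our argument has a parallel in Wang's proof \cite{W} that the Whitehead manifold carries no complete metric of positive scalar curvature. Its analytic core is the \emph{extrinsic Cohn-Vossen inequality}, which bounds a curvature integral over a complete stable minimal surface with no assumption on the area. To prove it, Wang takes a positive solution of the Jacobi equation, supplied by stability \cite{FS}. He divides the equation by this solution and integrates. The resulting logarithmic gradient term has a favourable sign, so nothing needs to be known about the size of the solution.

No closed minimal hypersurface of the sphere is stable. We observe that embeddedness supplies a different positive function, namely $1/\sigma$. It is a supersolution of
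$$-\Delta+|A|^2-n,$$
which is the Jacobi operator with the sign of $|A|^2$ reversed. The same division and integration then give the following inequality.

\begin{theorem}\label{D}
Let $\Sigma$ be as in Theorem \ref{A}. For every Lipschitz function $f$ on $\Sigma$,
\begin{equation}\label{CV}
\int_\Sigma (n-|A|^2)f^2\,dv+\int_\Sigma|\nabla f+f\nabla\log\sigma|^2\,dv\leq\int_\Sigma|\nabla f|^2\,dv.
\end{equation}
In particular, the lowest eigenvalue of $-\Delta+|A|^2$ is at least $n$.
\end{theorem}

We prove Theorems \ref{A} and \ref{D} for a class of singular hypersurfaces. It contains the link of every area-minimizing hypercone (see Corollary \ref{cone}).

\subsection{Rough idea of the proof}
Suppose for a moment that $\mu_\pm$ are smooth and that the principal curvatures $\lambda_i$ lie strictly between $-\mu_-$ and $\mu_+$. In a principal frame, the two-point method gives
\begin{equation}\label{rough}
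\Delta\mu_\pm\geq(n-|A|^2)\mu_\pm+2\sum_i\frac{(\nabla_i\mu_\pm)^2}{\mu_\pm\mp\lambda_i}.
\end{equation}
For each $i$, the two denominators add up to $\sigma$. Adding the two inequalities and using Cauchy--Schwarz therefore removes the $\lambda_i$:
$$\Delta\log\sigma\geq n-|A|^2+|\nabla\log\sigma|^2.$$
Integration gives the inequality in Theorem \ref{A}. If equality holds, the constants are first eigenfunctions of $-\Delta+|A|^2$, so $|A|^2\equiv n$.

\subsection{Main difficulties in the proof}

\subsubsection{The gradient term}
Simons' identity and the refined Kato inequality give only
$$\Delta\log|A|\geq n-|A|^2-\big(1-\tfrac2n\big)\big|\nabla\log|A|\big|^2.$$
For $n\geq3$, the last term has the wrong sign. The same loss can occur in \eqref{rough} if one uses a single side of $\Sigma$, since $\mu_+-\lambda_i$ can be as large as $n\mu_+$. This is why we use both sides.

\subsubsection{The diagonal}
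A maximal ball may touch $\Sigma$ only at $x$. Then there is no second point to vary, and a denominator in \eqref{rough} vanishes. In this case the ball forces certain components of $\nabla A$ to vanish, and we obtain the same formula from Simons' identity.

\subsubsection{Regularity}
The functions $\mu_\pm$ need not be differentiable. We show that they are locally semiconvex, and we compute with smooth functions which touch them from below.

\subsection{Organization of the paper}
Section 2 collects background material. Section 3 studies the touching balls on one side of $\Sigma$. In Section 4 we combine the two sides and prove Theorem \ref{D}. Section 5 relates the total curvature to the index. Section 6 contains the proofs of Theorems \ref{A} and \ref{B} and of Corollary \ref{C}. Two auxiliary lemmas are proved in the appendices.

\section{Background}

\subsection{Minimal hypersurfaces of the sphere}
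We write $x$ for the position vector and $D$ for the derivative in $\R^{n+2}$. Our sign convention is $D_X\nu=-AX$, and we set $A(X,Y)=\la AX,Y\ra$. A unit speed geodesic $\gamma$ of $\Sigma$ satisfies
\begin{equation}\label{geo}
\gamma''=A(\gamma',\gamma')\nu-\gamma.
\end{equation}
By the Codazzi equation, $\nabla A$ is a symmetric $3$-tensor. On a minimal hypersurface,
\begin{equation}\label{basic}
\Delta x=-nx,\qquad \Delta\nu=-|A|^2\nu,\qquad \Delta A=(n-|A|^2)A.
\end{equation}
The last formula is Simons' identity \cite{Sim}. Any two closed minimal hypersurfaces of $\Sp^{n+1}$ intersect \cite{Fr}, so a closed embedded one is connected.

\begin{theorem}[\cite{CCK,Law}]\label{local}
A connected minimal hypersurface of $\Sp^{n+1}$ with $|A|^2\equiv n$, complete or not, is an open part of a Clifford hypersurface.
\end{theorem}

\subsection{Admissible hypersurfaces}
A reader interested only in closed hypersurfaces may take $Z=\emptyset$ and $\eta_j\equiv1$ in what follows.

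\begin{definition}\label{adm}
Let $\Sigma\subset\Sp^{n+1}$ be a connected, smoothly embedded minimal hypersurface without boundary, such that $Z:=\overline\Sigma\setminus\Sigma$ is closed. We call $\Sigma$ \emph{admissible} if
\begin{enumerate}[leftmargin=22pt]
\item[(a)] $\mathcal H^{n-2}(Z)=0$, and there is a constant $C$ with $|\Sigma\cap B(p,r)|\leq Cr^n$ for all $p$ and $r$;
\item[(b)] whenever an open geodesic ball of $\Sp^{n+1}$ is disjoint from $\Sigma$, its boundary is disjoint from $Z$.
\end{enumerate}
\end{definition}

Closed embedded minimal hypersurfaces are admissible. The following standard facts are proved in Appendix A.

\begin{lemma}\label{cut}
\textnormal{(1)} An admissible hypersurface $\Sigma$ is two-sided. There are compactly supported Lipschitz functions $\eta_j:\Sigma\to[0,1]$ such that $\int_\Sigma|\nabla\eta_j|^2dv\to0$ and, on each compact subset of $\Sigma$, $\eta_j=1$ for large $j$.

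\textnormal{(2)} If a cone in $\R^{n+2}$ is an area-minimizing boundary, then the regular part of its link is admissible.
\end{lemma}

\subsection{Semiconvex functions}
A function is \emph{locally semiconvex} if, in local coordinates, it is the sum of a convex function and a smooth function. The supremum of a family of functions which is bounded in $C^2$ is locally semiconvex.

A locally semiconvex function $h$ is locally Lipschitz and has a second order Taylor expansion at almost every point. Its distributional Hessian is the sum of this pointwise Hessian and a non-negative singular measure (see \cite[Chapter 6]{EG}). Hence, for every compactly supported Lipschitz function $\varphi\geq0$,
\begin{equation}\label{weak}
\int_\Sigma\varphi\,\Delta h\,dv\leq-\int_\Sigma\la\nabla\varphi,\nabla h\ra\,dv,
\end{equation}
where $\Delta h$ is the pointwise Laplacian.

\subsection{Min-max widths}
Let $\mathcal Z$ be the space of mod $2$ flat $n$-cycles in $\Sp^{n+1}$. The sets of finite perimeter form a double cover of $\mathcal Z$ under $\Omega\mapsto\partial\Omega$. Let $\bar\lambda\in H^1(\mathcal Z;\mathbb Z_2)$ be the class of this cover.

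A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to $\mathcal Z$, without concentration of mass, such that $\Phi^*\bar\lambda^p\neq0$. The width $\omega_p$ is the infimum, over all $p$-sweepouts, of the supremum of the mass (see \cite{MN17}).

\begin{theorem}[\cite{MN16}, \cite{Li}]\label{minmax}
Let $2\le n\leq6$ and $p\geq1$. There are disjoint, closed, connected, embedded minimal hypersurfaces $\Sigma_1,\dots,\Sigma_l$ of $\Sp^{n+1}$ and positive integers $m_i$ such that $\omega_p=\sum_i m_i|\Sigma_i|$ and $\sum_i\operatorname{index}(\Sigma_i)\leq p$.
\end{theorem}

\section{Touching balls}

In this section, $\Sigma$ is an admissible hypersurface. We define $k(x,y)$ by \eqref{k} for $x\in\Sigma$ and $y\in\overline\Sigma\setminus\{x\}$, and we define $\mu_\pm$ and $\sigma$ by \eqref{mu}. Replacing $\nu$ by $-\nu$ exchanges $\mu_+$ with $\mu_-$ and replaces $A$ by $-A$. It is therefore enough to study $\mu:=\mu_+$.

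\begin{lemma}\label{semi}
The function $\mu$ is finite and locally semiconvex, and $\mu-A$ is positive semidefinite. At each $x\in\Sigma$, at least one of the following holds:
\begin{enumerate}[leftmargin=25pt]
\item[(I)] $\mu(x)=k(x,y)$ for some $y\in\Sigma\setminus\{x\}$;
\item[(II)] $\mu(x)$ is the largest principal curvature at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x_0\in\Sigma$. An orthonormal frame near $x_0$ identifies the unit tangent vectors with points $\theta\in\Sp^{n-1}$. For $x$ near $x_0$ and a small $s_0>0$, set
$$K(x,s,\theta):=k\big(x,\exp^\Sigma_x(s\theta)\big),\qquad 0<s\leq s_0.$$
The numerator and the denominator of $K$ are smooth in $(x,s,\theta)$. By \eqref{geo}, they equal $\frac12A(\theta,\theta)s^2+O(s^3)$ and $\frac12s^2+O(s^3)$ respectively. Hence $K$ extends smoothly to $s=0$, with $K(x,0,\theta)=A_x(\theta,\theta)$.

The hypersurface $\Sigma$ is embedded and open in $\overline\Sigma$. So there is $\delta>0$ with the following property: if $x,y\in\overline\Sigma$ are both within distance $2\delta$ of $x_0$, then $y=\exp_x^\Sigma(s\theta)$ for some $s\leq s_0$ and some $\theta$. For $|x-x_0|<\delta$, the number $\mu(x)$ is therefore the maximum over the two compact families
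$$K(x,s,\theta),\quad (s,\theta)\in[0,s_0]\times\Sp^{n-1},$$
and
$$k(x,y),\quad y\in\overline\Sigma,\ |y-x_0|\geq2\delta.$$
As functions of $x$, both families are bounded in $C^2$. Thus $\mu$ is finite and locally semiconvex. Taking $s=0$ shows that $\mu-A\geq0$.

If the maximum is attained at $s=0$, then (II) holds. Otherwise $\mu(x)=k(x,y)$ for some $y\in\overline\Sigma\setminus\{x\}$. The set
$$\{z\in\Sp^{n+1}:\ \la\nu(x)+\mu(x)x,z\ra>\mu(x)\}$$
is an open geodesic ball. It is disjoint from $\Sigma$ by the definition of $\mu$, and $y$ lies on its boundary. Definition \ref{adm}(b) gives $y\in\Sigma$, so (I) holds.
\end{proof}

The next proposition is a form of \eqref{rough} without denominators. In Case I, the computation is the $n$-dimensional version of the one in \cite{B1}. Its analogue for mean curvature flow, including the gradient term, is due to Brendle \cite{B2}.

\begin{proposition}\label{support}
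For each $x\in\Sigma$, there are a vector $b\in T_x\Sigma$ and a smooth function $\psi$ near $x$ such that $\psi\leq\mu$, $\psi(x)=\mu(x)$ and, at the point $x$,
\begin{equation}\label{supp}
\nabla\psi=(\mu-A)b,\qquad \Delta\psi=(n-|A|^2)\mu+2\la(\mu-A)b,b\ra.
\end{equation}
\end{proposition}

\begin{proof}
Below, $\mu$ and $\nu$ without an argument denote their values at $x$. Let $\{e_i\}$ be an orthonormal basis of $T_x\Sigma$ with $Ae_i=\lambda_ie_i$. The definition of $\mu$ says that
\begin{equation}\label{zeta}
\zeta(z):=\mu\,(1-\la x,z\ra)-\la\nu,z\ra\geq0\qquad\text{for all }z\in\Sigma.
\end{equation}
We treat the two cases of Lemma \ref{semi} separately.

\vspace{2mm}
\noindent\textbf{Case I:} $\mu=k(x,y)$ for some $y\in\Sigma\setminus\{x\}$.

Set $d:=1-\la x,y\ra>0$ and $b_i:=\la e_i,y\ra/d$, and let $b:=\sum_i b_ie_i$. We have $\la\nu,y\ra=\mu d$. Consider the reflection of $\R^{n+2}$ which exchanges $x$ and $y$:
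$$Rv:=v-\frac{\la v,y-x\ra}{d}\,(y-x).$$
It satisfies $R\nu=\nu+\mu x-\mu y$ and $Re_i=e_i-b_i(y-x)$. Consequently,
\begin{equation}\label{R}
\la x,Re_i\ra=d\,b_i,\qquad\la\nu,Re_i\ra=-\mu d\,b_i,\qquad\la e_i,Re_i\ra=1-d\,b_i^2.
\end{equation}

The function $\zeta$ attains its minimum at $y$, so $\nu+\mu x$ is orthogonal to $T_y\Sigma$. Hence both $Rx=y$ and $R\nu$ are orthogonal to $T_y\Sigma$. It follows that $R$ maps $T_x\Sigma$ isometrically onto $T_y\Sigma$. Near $x$, define
$$Y:=\exp^\Sigma_y\circ R\circ(\exp_x^\Sigma)^{-1}.$$
We regard $Y$ as a map into $\R^{n+2}$. By \eqref{geo} and the minimality of $\Sigma$ at $y$, we have at $x$
$$Y=y,\qquad\nabla_iY=Re_i,\qquad\Delta Y=-ny.$$

For $z\in\Sigma$ near $x$, put
$$P(z):=\la\nu(z),Y(z)\ra,\qquad Q(z):=1-\la z,Y(z)\ra,\qquad\psi:=P/Q.$$
Then $\psi(z)=k(z,Y(z))\leq\mu(z)$, with equality at $x$. By \eqref{R}, the first derivatives at $x$ are
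\begin{align*}
\nabla_iP&=-\lambda_i\la e_i,y\ra+\la\nu,Re_i\ra=-(\lambda_i+\mu)d\,b_i,\\
\nabla_iQ&=-\la e_i,y\ra-\la x,Re_i\ra=-2d\,b_i.
\end{align*}
Therefore $\nabla_i\psi=(\nabla_iP-\mu\nabla_iQ)/d=(\mu-\lambda_i)b_i$.

Using \eqref{basic}, \eqref{R} and $\sum_i\lambda_i=0$, we also find
\begin{align*}
\Delta P&=-|A|^2\la\nu,y\ra-2\sum_i\lambda_i\la e_i,Re_i\ra-n\la\nu,y\ra\\
&=d\big(2A(b,b)-(|A|^2+n)\mu\big),\\
\Delta Q&=2n\la x,y\ra-2\sum_i\la e_i,Re_i\ra=2d\big(|b|^2-n\big).
\end{align*}
Since $P=\psi Q$, we conclude that
\begin{align*}
\Delta\psi&=d^{-1}\big(\Delta P-\mu\Delta Q-2\la\nabla\psi,\nabla Q\ra\big)\\
&=(n-|A|^2)\mu+2A(b,b)-2\mu|b|^2+4\la(\mu-A)b,b\ra.
\end{align*}
This is \eqref{supp}.

\vspace{2mm}
\noindent\textbf{Case II:} $\mu$ is the largest principal curvature at $x$.

Let $V:=\ker(\mu-A)\subset T_x\Sigma$. We may assume that $e_1\in V$.

\vspace{1mm}
\noindent\textbf{Claim:} $\nabla A$ vanishes on $V\times V\times V$.
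\vspace{1mm}

Let $e\in V$ be a unit vector and let $\gamma$ be the geodesic of $\Sigma$ with $\gamma(0)=x$ and $\gamma'(0)=e$. From \eqref{geo},
$$\gamma''(0)=\mu\nu-x,\qquad\gamma'''(0)=\nabla A(e,e,e)\,\nu-(\mu^2+1)e.$$
Substituting into \eqref{zeta}, we get
$$0\leq\zeta(\gamma(s))=-\tfrac16\nabla A(e,e,e)\,s^3+O(s^4)$$
for small $s$ of either sign. Hence $\nabla A(e,e,e)=0$. Since $\nabla A$ is symmetric, polarization proves the claim.

\vspace{1mm}
Write $h_j:=\nabla A(e_1,e_1,e_j)$. Define $b_j:=h_j/(\mu-\lambda_j)$ if $\lambda_j<\mu$, and $b_j:=0$ if $\lambda_j=\mu$. By the claim,
\begin{equation}\label{hj}
h_j=(\mu-\lambda_j)b_j\qquad\text{for every }j.
\end{equation}
The vector $b:=\sum_jb_je_j$ is orthogonal to $e_1$. So there is a unit vector field $E$ near $x$ such that, at $x$,
$$E=e_1,\qquad\nabla_1E=b,\qquad\nabla_iE=0\quad(i\geq2).$$
Set $\psi:=A(E,E)$. By Lemma \ref{semi}, $\psi(z)\leq\mu(z)$, with equality at $x$.

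Since $|E|=1$, at $x$ we have $\la\nabla_jE,e_1\ra=0$ and $\la\Delta E,e_1\ra=-|b|^2$. Together with $Ae_1=\mu e_1$, this gives $\nabla_j\psi=h_j$ and
\begin{align*}
\Delta\psi&=(\Delta A)(e_1,e_1)+4\nabla A(e_1,e_1,b)+2A(b,b)+2A(\Delta E,e_1)\\
&=(n-|A|^2)\mu+4\sum_jh_jb_j+2A(b,b)-2\mu|b|^2.
\end{align*}
In the second line we used Simons' identity. Now \eqref{supp} follows from \eqref{hj}.
\end{proof}

\section{An extrinsic Cohn-Vossen inequality for embedded hypersurfaces}

In this section, $\Sigma$ is admissible and is not contained in an equator.

Since $\operatorname{tr}A=0$, Lemma \ref{semi} gives $\mu_\pm\geq0$. If $\sigma(x)=0$ at some point, then $k(x,\cdot)\equiv0$ and $\Sigma$ lies in the equator orthogonal to $\nu(x)$. Hence $\sigma$ is a positive, locally semiconvex function.

\begin{proposition}\label{sum}
At almost every point of $\Sigma$,
\begin{equation}\label{key}
\Delta\sigma\geq(n-|A|^2)\sigma+\frac{2|\nabla\sigma|^2}{\sigma}.
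\end{equation}
\end{proposition}

\begin{proof}
Let $x$ be a point at which $\sigma$ has a second order Taylor expansion. We apply Proposition \ref{support} to $\nu$ and to $-\nu$, and obtain functions $\psi_\pm$ and vectors $b^\pm$. The function $\psi_++\psi_-$ touches $\sigma$ from below at $x$. So at $x$ it has the same gradient as $\sigma$, and its Laplacian is at most $\Delta\sigma$.

In a principal frame at $x$, set $p_i:=\mu_+-\lambda_i$ and $q_i:=\mu_-+\lambda_i$. These numbers are non-negative and $p_i+q_i=\sigma$. From \eqref{supp},
\begin{align*}
\nabla_i\sigma&=p_ib_i^++q_ib_i^-,\\
\Delta\sigma&\geq(n-|A|^2)\sigma+2\sum_i\big(p_i(b_i^+)^2+q_i(b_i^-)^2\big).
\end{align*}
The Cauchy--Schwarz inequality gives
$$(\nabla_i\sigma)^2\leq(p_i+q_i)\big(p_i(b_i^+)^2+q_i(b_i^-)^2\big)=\sigma\big(p_i(b_i^+)^2+q_i(b_i^-)^2\big).$$
Summing over $i$ proves \eqref{key}.
\end{proof}

Inequality \eqref{key} is equivalent to $(-\Delta+|A|^2-n)\sigma^{-1}\geq0$. We now divide by the positive function and integrate (compare \cite[Section 5.3]{W}). The following statement contains Theorem \ref{D}.

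\begin{theorem}\label{general}
Inequality \eqref{CV} holds for every compactly supported Lipschitz function $f$ on $\Sigma$.
\end{theorem}

\begin{proof}
Put $X:=\nabla\log\sigma$. We multiply \eqref{key} by the Lipschitz function $f^2/\sigma$ and use \eqref{weak}:
\begin{align*}
\int_\Sigma\big(n-|A|^2+2|X|^2\big)f^2\,dv&\leq-\int_\Sigma\big\la\nabla(f^2/\sigma),\nabla\sigma\big\ra\,dv\\
&=\int_\Sigma\big(f^2|X|^2-2f\la\nabla f,X\ra\big)\,dv.
\end{align*}
Since $f^2|X|^2+2f\la\nabla f,X\ra=|\nabla f+fX|^2-|\nabla f|^2$, this is \eqref{CV}.
\end{proof}

\section{Total curvature and the Morse index}

In this section, $\Sigma$ is a closed embedded minimal hypersurface. Let $\tau_1<\tau_2\leq\cdots$ be the eigenvalues of
$$L:=-\Delta-|A|^2.$$
The index of $\Sigma$ is the number of $i$ with $\tau_i<n$. The two lemmas below are known (see \cite{Urb,ES,EI,Pe3}). We include their short proofs.

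\begin{lemma}\label{kernel}
If $\Sigma$ is not an equator, then $\dim\ker L\geq n+2$.
\end{lemma}

\begin{proof}
By \eqref{basic}, $\la a,\nu\ra\in\ker L$ for each $a\in\R^{n+2}$. It suffices to show that this function does not vanish identically when $|a|=1$.

Suppose that it does. Then the vector field $a-\la a,x\ra x$ is tangent to $\Sigma$. Its non-constant orbits are the meridians from $-a$ to $a$, so $\Sigma$ is a union of closed meridians. Each of them is tangent to $T_a\Sigma$ at $a$. Hence $\Sigma$ lies in an equator, a contradiction.
\end{proof}

\begin{lemma}\label{second}
We have $\displaystyle\tau_2|\Sigma|\leq\int_\Sigma(n-|A|^2)\,dv$.
\end{lemma}

\begin{proof}
Let $\varphi>0$ be a first eigenfunction of $L$. By the balancing lemma of Hersch and Li--Yau \cite{LY}, there is a conformal diffeomorphism $F$ of $\Sp^{n+1}$ with $\int_\Sigma\varphi F\,dv=0$ in $\R^{n+2}$. The components of $F$ are test functions for $\tau_2$, and their squares add up to one. Thus
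$$\tau_2|\Sigma|\leq\int_\Sigma\big(|\nabla F|^2-|A|^2\big)\,dv.$$

The conformal factor of $F$ has the form $1/w$, where $w=\sqrt{1+|a|^2}+\la a,x\ra$ for some $a\in\R^{n+2}$. So $|\nabla F|^2=nw^{-2}$ on $\Sigma$. We have $\Delta w=-n\la a,x\ra$ and
$$w^2-2w\la a,x\ra=1+|a|^2-\la a,x\ra^2=1+\la a,\nu\ra^2+|\nabla w|^2.$$
It follows that
$$\Delta\log w=\frac n2\Big(\frac{1+\la a,\nu\ra^2}{w^2}-1\Big)+\frac{n-2}{2}\,\frac{|\nabla w|^2}{w^2}\geq\frac n2\big(w^{-2}-1\big).$$
Integrating, we get $\int_\Sigma|\nabla F|^2dv\leq n|\Sigma|$, and the lemma follows.
\end{proof}

\section{The proofs of the main theorems}

Theorem \ref{A} is the case $Z=\emptyset$ of the next result.

\begin{theorem}\label{main}
Let $\Sigma$ be an admissible hypersurface which is not contained in an equator. Then
$$\int_\Sigma|A|^2\,dv\geq n|\Sigma|+\int_\Sigma|\nabla\log\sigma|^2\,dv.$$
Moreover, $\int_\Sigma|A|^2dv=n|\Sigma|$ if and only if $\overline\Sigma$ is a Clifford hypersurface.
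\end{theorem}

\begin{proof}
The volume $|\Sigma|$ is finite, and we may assume that $|A|^2$ is integrable. We apply Theorem \ref{general} to the functions $\eta_j$ of Lemma \ref{cut} and let $j\to\infty$. Dominated convergence and Fatou's lemma give the inequality.

Suppose that $\int_\Sigma|A|^2dv=n|\Sigma|$. Let $\varphi\in C^\infty_c(\Sigma)$ and $t\in\R$. We apply Theorem \ref{general} to $f=\eta_j+t\varphi$, discard the second integral in \eqref{CV} and let $j\to\infty$. This gives
$$0\leq2t\int_\Sigma(|A|^2-n)\varphi\,dv+t^2\int_\Sigma\big(|\nabla\varphi|^2+(|A|^2-n)\varphi^2\big)\,dv.$$
Since this holds for all $t$, the coefficient of $t$ is zero. As $\varphi$ is arbitrary, $|A|^2\equiv n$.

By Theorem \ref{local}, $\Sigma$ is an open subset of a Clifford hypersurface $T$. It is closed in $T\setminus Z$. Because $\mathcal H^{n-2}(Z)=0$, the set $T\setminus Z$ is connected and dense in $T$. Hence $\overline\Sigma=T$. The converse holds because $|A|^2\equiv n$ on a Clifford hypersurface.
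\end{proof}

\begin{remark}
For a closed surface of genus $g$ in $\Sp^3$, one has $\int_\Sigma(|A|^2-2)\,dv=8\pi(g-1)$. So the equality case recovers Brendle's theorem \cite{B1} that an embedded minimal torus is a Clifford torus.
\end{remark}

Theorem \ref{main} and Lemma \ref{cut}(2) give the following statement, in which the cone may have non-isolated singularities.

\begin{corollary}\label{cone}
Let a cone in $\R^{n+2}$ be an area-minimizing boundary other than a hyperplane, and let $\Sigma$ be the regular part of its link. Then $\int_\Sigma|A|^2dv\geq n|\Sigma|$, with equality only if the link is a Clifford hypersurface.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $\Sigma$ is neither an equator nor a Clifford hypersurface. Theorem \ref{A} gives $\int_\Sigma|A|^2dv>n|\Sigma|$. By Lemma \ref{second}, $\tau_1<\tau_2<0$. By Lemma \ref{kernel}, zero is an eigenvalue of $L$ of multiplicity at least $n+2$. Hence $L$ has at least $n+4$ eigenvalues less than $n$, and the index of $\Sigma$ is at least $n+4$.
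\end{proof}

For Corollary \ref{C} we need two strict bounds, which are proved in Appendix B.

\begin{lemma}\label{width}
For $n\geq2$, one has $|\Sp^n|<\omega_{n+3}(\Sp^{n+1})<2|\Sp^n|$.
\end{lemma}

\begin{proof}[Proof of Corollary \ref{C}]
We apply Theorem \ref{minmax} with $p=n+3$. Since closed minimal hypersurfaces of the sphere intersect, $l=1$. Thus $\omega_{n+3}=m|\Sigma|$, where $\Sigma$ is embedded and has index at most $n+3$. The monotonicity formula gives $|\Sigma|\geq|\Sp^n|$. By Lemma \ref{width}, $m=1$ and $\Sigma$ is not an equator. Theorem \ref{B} shows that $\Sigma$ is a Clifford hypersurface.

For $n=3$, every Clifford hypersurface is congruent to $\Sp^1(\sqrt{1/3})\times\Sp^2(\sqrt{2/3})$. Its volume is $\frac{2\pi}{\sqrt3}\cdot\frac{8\pi}{3}$.
\end{proof}

\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{cut}]
(1) Since $\mathcal H^{n-2}(Z)=0$, the open set $\Sp^{n+1}\setminus Z$ is simply connected. The hypersurface $\Sigma$ is properly embedded in this set, so it is two-sided.

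If $Z=\emptyset$, take $\eta_j\equiv1$. Otherwise, cover $Z$ by finitely many balls $B(p_i,r_i)$ with $p_i\in Z$, $r_i<1/j$ and $\sum_ir_i^{n-2}<1/j$. Let $\chi_i:\Sp^{n+1}\to[0,1]$ vanish on $B(p_i,r_i)$, equal one outside $B(p_i,2r_i)$ and satisfy $|\nabla\chi_i|\leq1/r_i$. The function $\eta_j:=\min_i\chi_i$ has compact support in $\Sigma$. It equals one at distance more than $2/j$ from $Z$, and
$$\int_\Sigma|\nabla\eta_j|^2\,dv\leq\sum_ir_i^{-2}\,C(2r_i)^n\leq 2^nC/j.$$

(2) We use the regularity theory of minimizing boundaries \cite[Sections 36--37]{Si}. The singular set of the link is empty for $n\leq6$, and has dimension at most $n-7$ otherwise. The volume bound follows from the monotonicity formula. This proves (a). The regular part of the cone is connected \cite{BG}, and hence so is the regular part of the link.

Suppose that a ball disjoint from the link has a point $y$ of the link on its boundary. Then every tangent cone of our cone at $y$ lies in a closed half-space. A minimizing cone in a half-space is a hyperplane, so $y$ is a regular point. This proves (b).
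\end{proof}

\section*{Appendix B}

The arguments below use the Borsuk--Ulam principle and polynomial sweepouts, as in Guth \cite{Gu}.

\begin{proof}[Proof of Lemma \ref{width}]
\textbf{Step 1:} The lower bound.

For a set $\Omega$ of finite perimeter, let
$$G(\Omega):=\int_\Omega(1,x)\,dx-\int_{\Sp^{n+1}\setminus\Omega}(1,x)\,dx\in\R^{n+3}.$$
The map $G$ is continuous, and it changes sign when $\Omega$ is replaced by its complement.

Let $\Phi:X\to\mathcal Z$ be an $(n+3)$-sweepout. Suppose that $G(\Omega)\neq0$ whenever $\partial\Omega\in\Phi(X)$. Then $G$ induces a map $X\to\mathbb{RP}^{n+2}$ which pulls the generator of $H^1$ back to $\Phi^*\bar\lambda$. This gives $\Phi^*\bar\lambda^{n+3}=0$, a contradiction.

Hence $\omega_{n+3}$ is at least the infimum of the perimeter on $\{G=0\}$. By compactness and lower semicontinuity, the infimum is attained. A minimizer has half the volume of the sphere and satisfies $\int_\Omega x\,dx=0$, so it is not a hemisphere. By the equality case of the isoperimetric inequality, its perimeter is greater than $|\Sp^n|$.

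\vspace{2mm}
\noindent\textbf{Step 2:} The upper bound.

Let $\mathcal P$ be the $(n+4)$-dimensional space of functions
$$P(x)=c+\la a,x\ra+c'(x_1^2+x_2^2)$$
on $\Sp^{n+1}$. For $P\neq0$, the zero set has measure zero, so $\{P<0\}$ depends continuously on $P$. Replacing $P$ by $-P$ replaces this set by its complement. Hence the map $[P]\mapsto\partial\{P<0\}$ pulls $\bar\lambda$ back to the generator of $H^1(\mathbb{RP}^{n+3};\mathbb Z_2)$.

By Crofton's formula, the mass of $\partial\{P<0\}$ is at most $\frac12|\Sp^n|$ times the mean number of zeros of $P$ on a great circle. On almost every great circle, $P$ is a nonzero trigonometric polynomial of degree at most two, so it has at most four zeros. The same formula, applied in small balls, excludes concentration of mass. We have thus obtained an $(n+3)$-sweepout with masses at most $2|\Sp^n|$.

It remains to make this bound uniformly strict. Fix $P_0\neq0$ in $\mathcal P$. Consider the great circle in the $(x_1,x_2)$-plane and the great circles in $\{x_1=x_2=0\}$. On each of them, $P_0$ has degree at most one. If $P_0$ vanished on all of them, then $c$, $a$ and $c'$ would be zero. So on some great circle $\Gamma$, the function $P_0$ is a nonzero trigonometric polynomial of degree at most one.

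Such a function has no zero, two simple zeros, or one zero with nonzero second derivative. Every function $C^2$-close to it therefore has at most two zeros. In particular, every $P$ near $P_0$ has at most two zeros on every great circle near $\Gamma$. These circles form a set of positive measure. Hence there is $\epsilon>0$ such that the mass is at most $2|\Sp^n|-\epsilon$ in a neighborhood of $[P_0]$. The compactness of $\mathbb{RP}^{n+3}$ completes the proof.
\end{proof}

\begin{thebibliography}{CdCK70}

\bibitem[Ali06]{Al} L. J. Al\'ias, {\it On the stability index of minimal and constant mean curvature hypersurfaces in spheres}, Rev. Un. Mat. Argentina {\bf 47} (2006), 39--61.

\bibitem[And12]{An} B. Andrews, {\it Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. {\bf 16} (2012), 1413--1418.

\bibitem[ALM13]{ALM} B. Andrews, M. Langford and J. McCoy, {\it Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 30} (2013), 23--32.

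\bibitem[AL15]{AL} B. Andrews and H. Li, {\it Embedded constant mean curvature tori in the three-sphere}, J. Differential Geom. {\bf 99} (2015), 169--189.

\bibitem[BG72]{BG} E. Bombieri and E. Giusti, {\it Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. {\bf 15} (1972), 24--46.

\bibitem[Bre13]{B1} S. Brendle, {\it Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. {\bf 211} (2013), 177--190.

\bibitem[Bre15]{B2} S. Brendle, {\it A sharp bound for the inscribed radius under mean curvature flow}, Invent. Math. {\bf 202} (2015), 217--237.

\bibitem[CW24]{CW} H. Chen and P. Wang, {\it On the index of minimal hypersurfaces in $\Sp^{n+1}$ with $\lambda_1<n$}, preprint (2024).

\bibitem[CdCK70]{CCK} S. S. Chern, M. do Carmo and S. Kobayashi, {\it Minimal submanifolds of a sphere with second fundamental form of constant length}, in Functional Analysis and Related Fields, Springer (1970), 59--75.

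\bibitem[CG26]{CG} O. Chodosh and M. Gianocca, {\it Minimal hypersurfaces of Morse index one}, arXiv:2607.27444.

\bibitem[ElS93]{ES} A. El Soufi, {\it Applications harmoniques, immersions minimales et transformations conformes de la sph\`ere}, Compositio Math. {\bf 85} (1993), 281--298.

\bibitem[EI00]{EI} A. El Soufi and S. Ilias, {\it Second eigenvalue of Schr\"odinger operators and mean curvature}, Comm. Math. Phys. {\bf 208} (2000), 761--770.

\bibitem[EG92]{EG} L. C. Evans and R. F. Gariepy, {\it Measure theory and fine properties of functions}, CRC Press (1992).

\bibitem[FCS80]{FS} D. Fischer-Colbrie and R. Schoen, {\it The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature}, Comm. Pure Appl. Math. {\bf 33} (1980), 199--211.

\bibitem[Fra66]{Fr} T. Frankel, {\it On the fundamental group of a compact minimal submanifold}, Ann. of Math. {\bf 83} (1966), 68--73.

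\bibitem[GL22]{GL} J. Ge and F. Li, {\it A lower bound for $L_2$ length of second fundamental form on minimal hypersurfaces}, Proc. Amer. Math. Soc. {\bf 150} (2022), 2671--2684.

\bibitem[GBD99]{GBD} I. Guadalupe, A. Brasil Jr. and J. A. Delgado, {\it A characterization of the Clifford torus}, Rend. Circ. Mat. Palermo {\bf 48} (1999), 537--540.

\bibitem[Gut09]{Gu} L. Guth, {\it Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. {\bf 18} (2009), 1917--1987.

\bibitem[Law69]{Law} H. B. Lawson, {\it Local rigidity theorems for minimal hypersurfaces}, Ann. of Math. {\bf 89} (1969), 187--197.

\bibitem[LY82]{LY} P. Li and S.-T. Yau, {\it A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. {\bf 69} (1982), 269--291.

\bibitem[Li23]{Li} Y. Li, {\it An improved Morse index bound of min-max minimal hypersurfaces}, Calc. Var. Partial Differential Equations {\bf 62} (2023).

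\bibitem[MN14]{MN14} F. C. Marques and A. Neves, {\it Min-max theory and the Willmore conjecture}, Ann. of Math. {\bf 179} (2014), 683--782.

\bibitem[MN16]{MN16} F. C. Marques and A. Neves, {\it Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. {\bf 4} (2016), 463--511.

\bibitem[MN17]{MN17} F. C. Marques and A. Neves, {\it Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. {\bf 209} (2017), 577--616.

\bibitem[Nur16]{Nur} C. Nurser, {\it Low min-max widths of the round three-sphere}, Ph.D. thesis, Imperial College London (2016).

\bibitem[Per01]{Pe1} O. Perdomo, {\it Low index minimal hypersurfaces of spheres}, Asian J. Math. {\bf 5} (2001), 741--749.

\bibitem[Per04a]{Pe2} O. Perdomo, {\it Rigidity of minimal hypersurfaces of spheres with two principal curvatures}, Arch. Math. (Basel) {\bf 82} (2004), 180--184.

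\bibitem[Per04b]{Pe3} O. Perdomo, {\it On the average of the scalar curvature of minimal hypersurfaces of spheres with low stability index}, Illinois J. Math. {\bf 48} (2004), 559--565.

\bibitem[Sim83]{Si} L. Simon, {\it Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. {\bf 3} (1983).

\bibitem[Sim68]{Sim} J. Simons, {\it Minimal varieties in Riemannian manifolds}, Ann. of Math. {\bf 88} (1968), 62--105.

\bibitem[Urb90]{Urb} F. Urbano, {\it Minimal surfaces with low index in the three-dimensional sphere}, Proc. Amer. Math. Soc. {\bf 108} (1990), 989--992.

\bibitem[Wan19]{W} J. Wang, {\it Contractible $3$-manifolds and positive scalar curvature (I)}, arXiv:1901.04605.

\end{thebibliography}
\end{document}
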